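\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{bm}
\usepackage{natbib}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Kn}{\mathcal{K}}
\newcommand{\Lo}{\mathcal{L}}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title{A spectral proof of the Manickam--Mikl\'os--Singhi conjecture}
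\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random sample drawn without replacement from a finite population need not reach the population mean very often. When one entry dominates all others, a sample of size $k$ out of $n$ does so with probability only $k/n$. Manickam, Mikl\'os and Singhi conjectured in 1988 that this is the worst case as soon as $n\ge 4k$. Equivalently, any $n\ge4k$ real numbers with nonnegative sum should have at least $\binom{n-1}{k-1}$ nonnegative $k$-sums. In this work, we prove the conjecture. We treat all $k\ge8$, and show that stars are then the only extremal families; the values $k\le7$ were settled by Hartke and Stolee. The proof bounds the mean excess of a sample sum in terms of its exceedance probability, using the spectra of the Johnson and Kneser graphs, and applies these bounds after removing one or two of the largest entries. Applications to perfect fractional matchings and to Bernoulli sums with signed weights are given.
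\end{abstract}

\section{Introduction}

\emph{Small-deviation inequalities} bound from below the probability that a random sum lies on a prescribed side of its mean, or close to it \citep{feige2006}. A basic instance concerns sampling without replacement. Given real numbers $x_1,\ldots,x_n$ with nonnegative sum, one asks how many of the $\binom nk$ sums of $k$ entries must be nonnegative. If $x_1=n-1$ and all other entries equal $-1$, the nonnegative sums are exactly those that involve $x_1$. Their index sets form a \emph{star}, and there are $\binom{n-1}{k-1}$ of them.

The \emph{Manickam--Mikl\'os--Singhi (MMS) conjecture} states that no population does worse when $n\ge4k$ \citep{manickam1988number,manickam1988first}. It arose from the study of the first distribution invariant of the Johnson scheme \citep{bier1987}, and it is an analogue for weighted sums of the theorem of \citet{erdos1961} on intersecting families. Some condition on $n/k$ is needed, since the bound fails for $n=3k+1$ when $k\ge3$ (see Section~\ref{sec:sums}).

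The conjecture holds when $k$ divides $n$ \citep{manickam1988first}. For general $n$, the first results required $n$ to be superexponential in $k$ \citep{bier1987,manickam1988number,tyomkyn2012}. \citet{alon2012} reached $n\ge33k^2$ through a link with fractional covers and Feige's inequality, and \citet{chowdhury2014} lowered this to $n\ge8k^2$ by an eigenvalue argument. \citet{pokrovskiy2015} obtained the linear range $n\ge10^{46}k$. In the other direction, \citet{hartke2014} verified the conjecture for $k\le7$ by a computer search based on linear programming. An argument for the general case was put forward by \citet{blinovsky2014}, but the problem has continued to be treated as open. Recently, \citet{milojevic2026} studied a counterpart for independent Bernoulli variables with positive weights. Their conjecture was proved by \citet{liu2026}, who also obtained the MMS bound for large $n\ge3k$ when the negative entries are all equal and the number of nonnegative entries is bounded.

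In this work, we prove the MMS bound for all $k\ge8$ and all $n\ge4k$, and we determine the cases of equality. Together with the result of \citet{hartke2014}, this settles the conjecture. Our argument for $k\ge8$ uses no computer assistance and no limiting procedure.

Instead of studying the indicator of the nonnegative sets, we work mainly with the positive part of the sample sum. Its spectral weight above level one is controlled by a Poincar\'e-type inequality, in the manner of the proof of the sharp Khinchin--Kahane inequality by \citet{latala1994}. Its weight at level one is controlled either by conditional exceedance probabilities or by the ratio-bound argument that \citet{lovasz1979} used for the Erd\H{o}s--Ko--Rado theorem. We obtain upper bounds on the mean excess of a sum that is rarely nonnegative. These are compared with first-moment lower bounds, found by conditioning on the largest entries. Such conditioning is a familiar device in this area \citep{alon2012,liu2026}. Populations that are close to a star are handled separately, by an expander mixing argument \citep{alon1988}.

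Section~\ref{sec:background} recalls a standard reduction of the problem and the spectral facts that we need. Section~\ref{sec:main} states the main theorem, the exceedance inequalities behind it, and the four regimes into which the proof splits. Two applications follow in Section~\ref{sec:application}, and Section~\ref{sec:discussion} comments on the constant $4$. The main proofs are collected in Section~\ref{sec:proofs}. They use two lemmas that are proved in the Supplementary Material at the end of the paper.

Throughout, $[n]=\{1,\ldots,n\}$, vectors are set in bold, and $x(T)=\sum_{i\in T}x_i$ for $\vx\in\RR^n$ and $T\subseteq[n]$. A vector is \emph{ordered} if its entries are nonincreasing. We write $s_+=\max(s,0)$ and $s_-=\max(-s,0)$. Unless stated otherwise, $T$ is a uniformly random $k$-subset of the index set of the population at hand.

\section{Background}\label{sec:background}

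\subsection{Nonnegative sums and stars}\label{sec:sums}

Since $\binom{n-1}{k-1}/\binom nk=k/n$, the MMS conjecture asserts that, for $n\ge4k$,
\begin{equation}\label{eq:mms}
\PP[x(T)\ge0]\ge\frac kn\qquad\text{for every }\vx\in\RR^n\text{ with }x([n])\ge0.
\end{equation}
A \emph{star} is the family of all $k$-subsets of $[n]$ that contain a fixed index. To see that \eqref{eq:mms} can fail for smaller $n$, take $n=3k+1$, three entries equal to $-(3k-2)$, and all other entries equal to $3$. A $k$-sum is then nonnegative only if it avoids the negative entries, and $\binom{3k-2}{k}<\binom{3k}{k-1}$ for $k\ge3$.

We use two known results on these families. First, \eqref{eq:mms} holds whenever $k\le7$ and $n\ge4k$ \citep{hartke2014}. Second, if $n>2k$, then a family of $\binom{n-1}{k-1}$ pairwise intersecting $k$-subsets of $[n]$ is a star. This is the equality case of the Erd\H{o}s--Ko--Rado theorem \citep[see][]{godsil2016}. The following reduction is standard, and we include its short proof in Section~\ref{sec:proof_main}.

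\begin{lem}[Reduction to $4k<n<5k$]\label{lem:reduction}
Fix $k$ and suppose that \eqref{eq:mms} holds for $4k<n<5k$. Then it holds for all $n\ge4k$. Moreover, if $n=4k$ or $n\ge5k$, equality forces the nonnegative $k$-sets to form a star.
\end{lem}

\subsection{Functions of a random sample}\label{sec:slice}

Let $N\ge2k$. We equip the real functions on $k$-subsets of $[N]$ with the inner product $\langle f,h\rangle=\EE[f(T)h(T)]$. Let $T^{ij}$ be the image of $T$ under the transposition of $i$ and $j$. The \emph{Johnson Laplacian} and the \emph{Kneser operator} are
\[
\Delta f(T)=\frac1N\sum_{i<j}\bigl\{f(T)-f(T^{ij})\bigr\},
\qquad
\Kn f(T)=\binom{N-k}{k}^{-1}\sum_{T':\,T'\cap T=\emptyset}f(T'),
\]
where $T'$ ranges over $k$-sets. Both are self-adjoint, and
\begin{equation}\label{eq:dirichlet}
\langle f,\Delta h\rangle=\frac1{2N}\sum_{i<j}\EE\Bigl[\bigl\{f(T)-f(T^{ij})\bigr\}\bigl\{h(T)-h(T^{ij})\bigr\}\Bigr].
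\end{equation}

\begin{lem}[Spectra of the Johnson and Kneser graphs]\label{lem:spectrum}
The space of functions on $k$-subsets of $[N]$ is an orthogonal sum $V_0\oplus\cdots\oplus V_k$, where $V_0$ consists of the constants and $V_1$ of the functions $T\mapsto y(T)$ with $y([N])=0$. On $V_j$, the operators $\Delta$ and $\Kn$ act as multiplication by
\[
\lambda_j=\frac{j(N+1-j)}{N}\qquad\text{and}\qquad\theta_j=(-1)^j\prod_{l=0}^{j-1}\frac{k-l}{N-k-l},
\]
respectively.
\end{lem}

\noindent Proofs can be found in \citet{godsil2016} and \citet{filmus2016}; the Kneser eigenvalues appear in \citet{lovasz1979}. Note that $\lambda_1=1$ and $\theta_1=-k/(N-k)$. For $j\ge2$, we have $\lambda_j\ge2-2/N$, $\theta_j\le\theta_2$ and $|\theta_j|\le|\theta_1|^j$.

\section{A sharp bound for nonnegative sums}\label{sec:main}

Section~\ref{sec:result} gives the main result and three inequalities that hold for general populations. Section~\ref{sec:regimes} explains how they are applied in the critical range $4k<n<5k$.

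\subsection{Main result and exceedance inequalities}\label{sec:result}

\begin{thm}[The MMS conjecture]\label{thm:main}
Let $k\ge1$ and $n\ge4k$, and let $x_1,\ldots,x_n$ be real numbers with nonnegative sum. Then at least $\binom{n-1}{k-1}$ of the $k$-subsets $T$ of $[n]$ satisfy $x(T)\ge0$. If $k\ge8$, equality holds if and only if these subsets form a star.
\end{thm}

The proof passes to subpopulations whose sum may have either sign. We describe them by the following quantities.

\begin{defn}\label{def:exceedance}
Let $k\ge2$, $N\ge2k$ and $\vz\in\RR^N$. The \emph{exceedance probability}, the \emph{mean excess} and the \emph{deficit} of $\vz$ are
\[
w=\PP[z(T)\ge0],\qquad \mu=\EE[z(T)_+],\qquad t=-\EE[z(T)].
\]
If $\vz$ is ordered, its \emph{slope} is
\[
\pi=\max_{1\le i<N}\PP[z(T)\ge0\mid i\in T,\ i+1\notin T].
\]
\end{defn}

\begin{prop}[Exceedance inequalities]\label{prop:exceedance}
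Let $\vz$ be an ordered vector as in Definition~\ref{def:exceedance}, and put
\[
g_N=\frac{k(N-k-1)}{N(N-1)},\qquad \kappa_N=\frac{N}{N-2},\qquad \psi(\beta)=\beta+\sqrt{\frac{\beta(1-\beta)}{10}}.
\]
\begin{enumerate}[label=(\roman*)]
\item \textbf{Universal bound.}\label{it:universal} If $\mu>0$, then
\[
(g_N-w)\,\mu\le\frac{k\,w\,t}{N-1}.
\]
Moreover, $w\ge g_N$ whenever $z([N])\ge0$.
\item \textbf{Bound for small slopes.}\label{it:slope} If $\mu>0$ and $\pi\le\vartheta\le1$, then
\[
1-\vartheta\le w\Bigl\{1+\kappa_N+(\kappa_N+\vartheta)\,\frac t\mu\Bigr\}.
\]
\item \textbf{Control of the slope.}\label{it:control} If $k\ge8$, $4k\le N\le5k$ and $w\le1/4$, then
\[
\pi\le\max\bigl\{\PP[z(T)\ge0\mid1\in T]+0.048,\ \psi(4w/3)\bigr\}.
\]
\end{enumerate}
\end{prop}

\noindent Part~\ref{it:universal} already gives \eqref{eq:mms} up to the factor $1-k/(n-1)$, for every $n\ge2k$. When $t=0$, part~\ref{it:slope} gives a lower bound for $w$ that is close to $(1-\pi)/2$. This is enough for \eqref{eq:mms} unless the largest entry has a strong effect on the sign of the sum.

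\subsection{The role of the two largest entries}\label{sec:regimes}

Let $k\ge8$ and $4k<n<5k$, let $\vx\in\RR^n$ be ordered with $x([n])=0$, and write $m=n-k$. The effect of the largest entry is measured by
\[
u=\PP[x(T)<0\mid1\in T],\qquad v=\PP[x(T)\ge0\mid1\notin T].
\]
Thus $u$ is the proportion of the star at $1$ that is lost, and $v$ is the proportion of its complement that is gained. We have
\begin{equation}\label{eq:uv}
\PP[x(T)\ge0]=\frac kn(1-u)+\frac mn\,v.
\end{equation}
To take the second entry into account, let $a_0$, $a_1$, $a_2$ and $a_{12}$ be the conditional probabilities of $\{x(T)\ge0\}$ given that $T\cap\{1,2\}$ equals $\emptyset$, $\{1\}$, $\{2\}$ and $\{1,2\}$, respectively. It is convenient to rescale $a_0$ as
\[
b=\frac{m-1}{k}\,a_0.
\]
If $u=0$, the nonnegative sets contain a star. Otherwise, $\vx$ falls in one of the regimes of Table~\ref{tab:regimes}.

\begin{table}[ht]
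\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{cllc}
\toprule
Regime & Largest entry & Second entry & Parts of Proposition~\ref{prop:exceedance}\\
\midrule
A & $u\ge0.55$ & any & \ref{it:slope}, \ref{it:control}\\
B & $0<u\le0.32$ & any & \ref{it:universal}\\
C & $0.32<u<0.55$ & $b>0.26$ and $a_2<0.36$ & \ref{it:slope}, \ref{it:control}\\
D & $0.32<u<0.55$ & $b\le0.26$ or $a_2\ge0.36$ & \ref{it:universal}\\
\bottomrule
\end{tabular}
\caption{The four regimes for a population with $u>0$, and the inequalities used in each.}
\label{tab:regimes}
\end{table}

\begin{prop}[The critical range]\label{prop:critical}
Let $k\ge8$ and $4k<n<5k$, and let $\vx\in\RR^n$ be ordered with $x([n])=0$. If $u>0$, then $\PP[x(T)\ge0]>k/n$.
\end{prop}

\paragraph{The two outer regimes.}
In regime A, no entry dominates, and Proposition~\ref{prop:exceedance} applies to $\vx$ itself. In regime B, most of the star is present. The complement of a lost set has positive sum, so it contains many gained sets. The spectrum of the Kneser graph allows this only if the gain exceeds the loss.

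\paragraph{The two intermediate regimes.}
In regimes C and D, we remove the largest entry and the two largest entries, respectively. The lost sets force the remaining population to have a large mean excess relative to its deficit. Proposition~\ref{prop:exceedance} shows that this is incompatible with a small gain.

\section{Application to fractional matchings and Bernoulli sums}\label{sec:application}

A \emph{perfect fractional matching} of a hypergraph assigns nonnegative weights to the edges so that the weights at each vertex add up to one. Its relation to the MMS conjecture, through linear programming duality, is due to \citet{alon2012}. Letting $n\to\infty$ in Theorem~\ref{thm:main} also gives a statement about independent variables.

\begin{prop}[Consequences of the MMS bound]\label{prop:applications}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textbf{Fractional matchings.}\label{it:matching} A $k$-uniform hypergraph with $n\ge4k$ vertices and more than $\binom{n-1}{k}$ edges has a perfect fractional matching.
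\item \textbf{Signed Bernoulli sums.}\label{it:bernoulli} Let $B_1,\ldots,B_d$ be independent Bernoulli variables with parameter $p\in(0,1/4]$, and let $S=\sum_{i=1}^d c_iB_i$ for arbitrary real numbers $c_1,\ldots,c_d$. Then $\PP[S\ge\EE S]\ge p$.
\end{enumerate}
\end{prop}

\noindent Both bounds are sharp, as shown by a hypergraph with an isolated vertex and by $S=B_1$. For positive weights, \citet{liu2026} proves part~\ref{it:bernoulli} in the larger range $p\le1/3$.

\section{Discussion}\label{sec:discussion}

We have shown that the MMS bound holds in the whole conjectured range. The inequalities of Proposition~\ref{prop:exceedance} are proved directly for sampling without replacement, with explicit dependence on the population size. This is why the argument works down to $k=8$ and meets the range covered by \citet{hartke2014}. For $k\le7$, Theorem~\ref{thm:main} rests on their computer-assisted result, and we make no claim about the cases of equality.

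We do not claim that the constant $4$ is optimal. Take three equal negative entries and $n-3$ equal positive entries, with sum zero. For $n>3k$, the nonnegative sets are those that avoid the negative entries, and their proportion tends to $(1-p)^3$ as $k/n\to p$. This limit is smaller than $p$ for $p>0.3177$, so the constant cannot be lowered to $3.14$. Our proof uses the condition $n>4k$ most tightly in Lemma~\ref{lem:excess}\ref{it:two}, and a smaller constant would need a different treatment of regime D.

\section{Proofs}\label{sec:proofs}

We first prove the exceedance inequalities, then treat the critical range, and finally deduce Theorem~\ref{thm:main} and its consequences. Lemmas~\ref{lem:weights} and~\ref{lem:excess} are proved in the Supplementary Material.

\subsection{Exceedance inequalities}

Let $\vz$ be an ordered vector as in Definition~\ref{def:exceedance}, and let $f(T)=z(T)_+$. Denote by $F_1$ and $F_2$ the squared norms of the projections of $f$ on $V_1$ and on $V_2\oplus\cdots\oplus V_k$. By orthogonality and the Cauchy--Schwarz inequality,
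\begin{equation}\label{eq:cs}
\|f\|^2=\mu^2+F_1+F_2,\qquad \mu^2\le w\,\|f\|^2.
\end{equation}

\begin{lem}[Spectral weights of the positive part]\label{lem:weights}
For every $\vartheta\ge\pi$, we have
\begin{align}
F_2&\le\kappa_N\,(\mu^2+t\mu),\label{eq:F2}\\
F_1&\le\frac{N-k}{k}\,\mu^2+\frac{k-1}{N-k-1}\,F_2,\label{eq:F1kneser}\\
F_1&\le\vartheta\,\bigl(\|f\|^2+t\mu\bigr).\label{eq:F1slope}
\end{align}
\end{lem}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:exceedance}]
\leavevmode
\begin{description}
\item[\ref{it:universal}] By \eqref{eq:F1kneser} and then \eqref{eq:F2},
\[
\|f\|^2\le\frac Nk\,\mu^2+\frac{N-2}{N-k-1}\,F_2
\le\frac Nk\,\mu^2+\frac{N}{N-k-1}\,(\mu^2+t\mu)
=\frac1{g_N}\Bigl(\mu^2+\frac{k\,t\mu}{N-1}\Bigr).
\]
If $\mu>0$, we insert this in $\mu^2\le w\|f\|^2$ and multiply by $g_N/\mu$ to get the first claim. Now let $z([N])\ge0$, so that $t\le0$. If $\mu>0$, the first claim gives $w\ge g_N$. If $\mu=0$, then $z(T)$ is nonpositive and has nonnegative mean. Hence it vanishes identically, and $w=1$.

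\item[\ref{it:slope}] Inserting \eqref{eq:F2} and \eqref{eq:F1slope} in the identity in \eqref{eq:cs} gives
\[
(1-\vartheta)\|f\|^2\le(1+\kappa_N)\mu^2+(\kappa_N+\vartheta)\,t\mu.
\]
We multiply by $w/\mu^2$ and use $w\|f\|^2\ge\mu^2$.

\item[\ref{it:control}] Let $A=\{z(T)\ge0\}$ and $\alpha_{lj}=\PP[A\mid l\in T,\ j\notin T]$. We claim that
\begin{equation}\label{eq:shift}
\alpha_{i,i+1}\le\alpha_{l,i+1}\le\alpha_{lj},\qquad l\le i<j.
\end{equation}
Indeed, transposing $l$ and $i$ maps $\{T:i\in T,\ i+1\notin T\}$ bijectively onto $\{T:l\in T,\ i+1\notin T\}$. Transposing $i+1$ and $j$ maps the latter family bijectively onto $\{T:l\in T,\ j\notin T\}$. Since $\vz$ is ordered, neither map decreases $z(T)$.

We also need two elementary facts. If an event $A$ has probability $a$, and $Y\ge0$ has relative variance $\nu=\Var[Y]/(\EE Y)^2$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bias}
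\frac{\EE[\ind_AY]}{\EE Y}\le a+\sqrt{a(1-a)\,\nu}.
\end{equation}
If $Y$ counts the marked items among $d$ items drawn without replacement from $M$, of which $h$ are marked, then $\nu=(M-d)(M-h)/\{dh(M-1)\}$.

Suppose first that $i\le N/2$. We condition on $1\in T$ and let $Y=|\{j>i:j\notin T\}|$. Averaging \eqref{eq:shift} over $j>i$, with $l=1$, shows that $\alpha_{i,i+1}$ is at most the left-hand side of \eqref{eq:bias}. Here $(M,d,h)=(N-1,N-k,N-i)$, so
\[
\nu=\frac{(k-1)(i-1)}{(N-k)(N-i)(N-2)}\le\frac{k-1}{N(N-k)}\le\frac{k-1}{12k^2}\le\frac7{768}.
\]
As $\tfrac12\sqrt{7/768}<0.048$, we get $\alpha_{i,i+1}\le\PP[A\mid1\in T]+0.048$.

Suppose next that $i>N/2$. We condition on $N\notin T$, let $Y=|T\cap[i]|$, and average \eqref{eq:shift} over $l\le i$, with $j=N$. Now $(M,d,h)=(N-1,k,i)$, so
\[
\nu=\frac{(N-1-k)(N-1-i)}{k\,i\,(N-2)}\le\frac{N-1-k}{kN}\le\frac4{5k}\le\frac1{10}.
\]
Hence $\alpha_{i,i+1}\le\psi(\beta)$, where $\beta=\PP[A\mid N\notin T]\le wN/(N-k)\le4w/3\le1/3$. Since $\psi$ increases on $[0,1/2]$, this gives $\alpha_{i,i+1}\le\psi(4w/3)$.\qedhere
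\end{description}
\end{proof}

\subsection{The critical range}

In this subsection, $\vx$ satisfies the assumptions of Proposition~\ref{prop:critical}, including $u>0$, and we use the notation of Section~\ref{sec:regimes}. Then $3k+1\le m\le4k-1$, and we put
\[
r=\frac km\in\Bigl(\frac14,\frac13\Bigr).
\]
If $x_2\le0$, then every $T$ containing $1$ satisfies $x(T)=-x([n]\setminus T)\ge0$, contrary to $u>0$. Hence $x_1\ge x_2>0$. The populations $(x_2,\ldots,x_n)$ and $(x_3,\ldots,x_n)$ have exceedance probabilities $v$ and $a_0$, and their deficits are
\[
t_1=\frac{k\,x_1}{n-1}>0,\qquad t_2=\frac{k\,(x_1+x_2)}{n-2}>0.
\]
Let $\mu_1$ and $\mu_2$ be their mean excesses.

\begin{lem}[Lower bounds on the mean excess]\label{lem:excess}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{it:one} We have $\mu_1\ge(4u-1)\,t_1$.
\item\label{it:two} We have $\mu_2>\min(L_0,L_1)\,t_2$, where
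\[
L_0=3.87\,u-1,\qquad L_1=1-2a_2+1.84\,(1-a_{12}).
\]
\end{enumerate}
\end{lem}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:critical}]
Suppose that $\PP[x(T)\ge0]\le k/n$. By \eqref{eq:uv}, this means that
\begin{equation}\label{eq:counter}
v\le r\,u.
\end{equation}
Conditioning on whether $2\in T$, we find
\[
v=\frac{k\,(a_2+b)}{n-1},\qquad u=\frac{m(1-a_1)+(k-1)(1-a_{12})}{n-1}.
\]
Thus \eqref{eq:counter} reads $a_2+b\le(n-1)u/m$. Since $(k-1)/m\le1/3$ and $a_1\ge a_2$, it follows that
\begin{equation}\label{eq:counter2}
a_2+b\le\frac{4u}3,\qquad b\le1-2a_2+\frac{1-a_{12}}3.
\end{equation}
We derive a contradiction in each regime of Table~\ref{tab:regimes}.

\begin{description}
\item[Regime A:] We apply Proposition~\ref{prop:exceedance} to $\vx$. Here $t=0$ and $w\le k/n<1/4$. Also $\mu>0$, because $x(T)$ has mean zero and takes a negative value. Since $1-u\le0.45$ and $\psi(1/3)<0.483$, part~\ref{it:control} gives $\pi\le0.498$. Part~\ref{it:slope} then yields
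\[
\PP[x(T)\ge0]\ge\frac{0.502}{1+\kappa_n}=0.251\,\frac{n-2}{n-1}>\frac{n-1}{4n}\ge\frac kn.
\]
The strict inequality is equivalent to $0.004\,n(n-2)>1$, which holds because $n\ge33$. This is a contradiction.

\item[Regime B:] All sets in this part are subsets of $\{2,\ldots,n\}$. Let $\Lo$ be the family of $(k-1)$-sets $U$ with $x_1+x(U)<0$; it has density $u$. For a $k$-set $W$, let $\chi(W)=\ind\{x(W)\ge0\}$, so that $\chi$ has mean $v$.

Draw a uniform $k$-set $W'$. Given $W'$, draw independently two uniform $(k-1)$-subsets $U,U'$ of $W'$ and a uniform $k$-set $W$ disjoint from $W'$. Put $\varphi(W')=\PP[U\in\Lo\mid W']$, which has mean $u$, and
\[
J=\PP[U\in\Lo,\ x(W)\ge0]=\langle\varphi,\Kn\chi\rangle.
\]
By symmetry, given $U$, the set $W$ is a uniform $k$-subset of the $m$ indices outside $U$. If $U\in\Lo$, the entries at these indices have sum $-x_1-x(U)>0$. Proposition~\ref{prop:exceedance}\ref{it:universal} therefore gives
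\begin{equation}\label{eq:Jlower}
J\ge g_m\,u=r(1-\rho)\,u,\qquad\text{where }\rho=\frac{k}{m-1}\le\frac13.
\end{equation}

For an upper bound on $J$, we first estimate the variance of $\varphi$. We have $\|\varphi\|^2=\PP[U\in\Lo,\ U'\in\Lo]$. Given $U$, each set obtained by exchanging one element of $U$ for one outside $U$ is the value of $U'$ with probability $1/(km)$, and otherwise $U'=U$. The transition operator from $U$ to $U'$ is thus $I-\frac{n-1}{km}\Delta$, where $\Delta$ acts on functions of $(k-1)$-sets. By Lemma~\ref{lem:spectrum}, its eigenvalues on the orthogonal complement of the constants are at most
\[
1-\frac{n-1}{km}=\frac{(k-1)(m-1)}{km}\le\frac r\rho.
\]
Hence $\Var[\varphi]\le(r/\rho)\,u(1-u)$.

If $W'$ contains some $U\in\Lo$, then $x(W')\le x_1+x(U)<0$. Thus $\varphi\chi=0$, and $J=\langle\varphi,(\Kn+cI)\chi\rangle$ for any constant $c$. The eigenvalues $\theta_j$ with $j\ge1$ lie in $[-\rho,\rho^2]$. With $c=(\rho-\rho^2)/2\le1/9$, we get $|\theta_j+c|\le\rho(1+\rho)/2$ for $j\ge1$, and so
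\begin{equation}\label{eq:Jupper}
J\le\frac{10}9\,uv+\frac{\rho(1+\rho)}2\sqrt{\frac r\rho\,u(1-u)\,v(1-v)}.
\end{equation}
By \eqref{eq:counter}, $v\le ru<1/2$, so that $v(1-v)\le ru(1-ru)\le ru(1-u/4)$. We combine \eqref{eq:Jlower} and \eqref{eq:Jupper} and divide by $ru$ to obtain
\[
\frac23\le1-\rho\le\frac{10}9\,u+\frac{\sqrt\rho\,(1+\rho)}2\sqrt{(1-u)\Bigl(1-\frac u4\Bigr)}
\le\frac{10}9\,u+0.385\Bigl(1-\frac{5u}8\Bigr).
\]
The last step uses $\rho\le1/3$, $2/(3\sqrt3)<0.385$ and the inequality between geometric and arithmetic means. The right-hand side is at most $0.385+0.871\,u$, which is below $0.664$ for $u\le0.32$. This is a contradiction.

\item[Regime C:] We apply Proposition~\ref{prop:exceedance} to $(x_2,\ldots,x_n)$. Here $N=n-1$ lies between $4k$ and $5k$, and $w=v\le u/3<1/4$. By part~\ref{it:control}, the slope satisfies
\[
\pi\le\max\{a_2+0.048,\ \psi(4u/9)\}.
\]
In this regime, \eqref{eq:counter2} gives $a_2<\min(4u/3-0.26,\ 0.36)$. Hence $\pi\le\vartheta$, with $\vartheta$ as in Table~\ref{tab:regimeC}.

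By Lemma~\ref{lem:excess}\ref{it:one}, $\mu_1\ge(4u-1)t_1>0$. Part~\ref{it:slope} and \eqref{eq:counter} now give, with $\kappa=\kappa_{n-1}$,
\[
1-\vartheta\le ru\Bigl(1+\kappa+\frac{\kappa+\vartheta}{4u-1}\Bigr).
\]
Since $r\le k/(3k+1)$, $\kappa\le2k/(2k-1)$ and $k\ge8$, we have
\[
r(1+\kappa)\le\frac{4k^2-k}{6k^2-k-1}\le\frac23,\qquad r\kappa\le\frac{2k^2}{6k^2-k-1}\le\frac{128}{375}<0.342.
\]
Consequently,
\[
1-\vartheta\le\frac{2u}3+\frac{(0.342+\vartheta/3)\,u}{4u-1}.
\]
Multiplying by $3(4u-1)$ gives $-8u^2+12.974\,u-3\le\vartheta(13u-3)$. In particular,
\[
Q_\vartheta(u):=-8u^2+12.97\,u-3-\vartheta\,(13u-3)\le0.
\]
However, $Q_\vartheta$ is concave, and it is positive at both ends of the relevant interval in Table~\ref{tab:regimeC}. This is a contradiction.

\item[Regime D:] If $b>0.26$, then $a_2\ge0.36$, and \eqref{eq:counter2} gives $b\le4(0.55)/3-0.36<3/8$. So $b<3/8$ throughout this regime.

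We apply Proposition~\ref{prop:exceedance}\ref{it:universal} to $(x_3,\ldots,x_n)$ and multiply by $(m-1)/k$. This gives
\[
(G-b)\,\mu_2\le\frac{k}{n-3}\,b\,t_2,\qquad\text{where }G=\frac{(m-1)(m-3)}{(n-2)(n-3)},
\]
an inequality that is trivially true if $\mu_2=0$. For fixed $k$, the quantity $G$ increases with $n$. Therefore
\[
G\ge\frac{3k(3k-2)}{(4k-1)(4k-2)}\ge\frac9{16},\qquad\frac k{n-3}\le\frac k{4k-2}\le\frac4{15},
\]
and hence
\[
\mu_2\le\Phi(b)\,t_2,\qquad\text{where }\Phi(b)=\frac{64\,b}{135-240\,b}.
\]
The function $\Phi$ is increasing and convex on $[0,3/8]$, and $\Phi(b)\le b$ for $b\le0.29$. To contradict Lemma~\ref{lem:excess}\ref{it:two}, it suffices to show that $\Phi(b)\le L_0$ and $\Phi(b)\le L_1$.

If $b\le0.26$, then $\Phi(b)\le\Phi(0.26)<0.23$, while $L_0>3.87(0.32)-1>0.23$. If $b>0.26$, then \eqref{eq:counter2} gives $u\ge\frac34(0.36+0.26)=0.465$, so that $L_0>0.79>8/15=\Phi(3/8)$. Thus $\Phi(b)\le L_0$ in both cases.

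The second inequality in \eqref{eq:counter2} gives $L_1\ge b$, so $\Phi(b)\le L_1$ when $b\le0.29$. If $b>0.29$, then $1-2a_2\le0.28$, and the same inequality gives
\[
L_1\ge1-2a_2+5.52\,\{b-(1-2a_2)\}\ge5.52\,b-1.2656.
\]
This linear function equals $0.3352>\Phi(0.29)$ at $b=0.29$, and $0.8044>\Phi(3/8)$ at $b=3/8$. By convexity, it exceeds $\Phi$ on $[0.29,3/8]$. Hence $\Phi(b)\le L_1$, which gives the last contradiction.\qedhere
\end{description}
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{cccccc}
\toprule
 & \multicolumn{2}{c}{Upper bound for} & & \multicolumn{2}{c}{Value of $Q_\vartheta$ at}\\
\cmidrule(lr){2-3}\cmidrule(lr){5-6}
Range of $u$ & $a_2+0.048$ & $\psi(4u/9)$ & $\vartheta$ & left end & right end\\
\midrule
$[0.32,\,0.36]$ & $0.268$ & $0.276$ & $0.28$ & $0.0064$ & $0.162$\\
$[0.36,\,0.40]$ & $0.322$ & $0.299$ & $0.33$ & $0.078$ & $0.182$\\
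$[0.40,\,0.55]$ & $0.408$ & $0.381$ & $0.41$ & $0.006$ & $0.012$\\
\bottomrule
\end{tabular}
\caption{The choice of $\vartheta$ in regime C. The values of $Q_\vartheta$ are exact.}
\label{tab:regimeC}
\end{table}

\subsection{The main theorem and its consequences}\label{sec:proof_main}

\begin{proof}[\normalfont\bfseries Proof of Lemma~\ref{lem:reduction}]
Let $x([n])\ge0$ and $P=\PP[x(T)\ge0]$. If $n=4k$, every partition of $[n]$ into four $k$-sets has a nonnegative part. Averaging over partitions gives $P\ge1/4$. Equality means that every partition has exactly one nonnegative part, so no two nonnegative sets are disjoint.

For $n\ge5k$, we use induction on $n$. Let $(T,T')$ be a uniform pair of disjoint $k$-sets. If $x(T)<0$, the $n-k\ge4k$ entries outside $T$ have positive sum. Applying \eqref{eq:mms} to them gives
\[
P-\PP[x(T)\ge0,\ x(T')\ge0]=\PP[x(T)<0,\ x(T')\ge0]\ge(1-P)\,\frac k{n-k}.
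\]
Hence $P\ge k/n$, and equality again implies that no two nonnegative sets are disjoint. In both cases, the equality case of the Erd\H{o}s--Ko--Rado theorem shows that an extremal family is a star.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:main}]
For $k\le7$, the bound is the result of \citet{hartke2014}. Let $k\ge8$. By Lemma~\ref{lem:reduction}, we may assume that $4k<n<5k$. We order the entries and subtract their mean, which can only shrink the family of nonnegative sets. If the centred vector has $u>0$, then Proposition~\ref{prop:critical} gives more than $\binom{n-1}{k-1}$ nonnegative sets. If $u=0$, the nonnegative sets of the original vector include the star at $1$. The bound follows, with equality exactly when there are no other nonnegative sets.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:applications}]
\leavevmode
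\begin{description}
\item[\ref{it:matching}] Suppose that there is no perfect fractional matching. By Farkas' lemma, there is a vector $\vy\in\RR^n$ with $y([n])>0$ and $y(e)\le0$ for every edge $e$. Subtracting the mean gives a vector $\vx$ with sum zero and $x(e)<0$ for every edge. By Theorem~\ref{thm:main}, there are at most $\binom nk-\binom{n-1}{k-1}=\binom{n-1}k$ edges.
\item[\ref{it:bernoulli}] For large $n$, let $k=\lfloor pn\rfloor$ and $\vz=(c_1,\ldots,c_d,0,\ldots,0)\in\RR^n$. Theorem~\ref{thm:main}, applied after centring, gives $\PP[z(T)\ge(k/n)\sum_ic_i]\ge k/n$. As $n\to\infty$, the law of $(\ind\{i\in T\})_{i\le d}$ converges in total variation to that of $(B_i)_{i\le d}$, and $k/n\to p$. Hence $\PP[S\ge\EE S-\varepsilon]\ge p$ for every $\varepsilon>0$, and we let $\varepsilon\downarrow0$.\qedhere
\end{description}
\end{proof}

\clearpage
\appendix

\section*{Supplementary material}

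\section{Additional proofs}

\begin{proof}[\normalfont\bfseries Proof of Lemma~\ref{lem:weights}]
Let $h(T)=z(T)+t$. This function belongs to $V_1$, so $\Delta h=h$. Since $f(T)z(T)=f(T)^2$, we have $\langle f,h\rangle=\|f\|^2+t\mu$.

\begin{description}
\item[Inequality \eqref{eq:F2}:] For real $s$ and $s'$, we have $(s_+-s'_+)^2\le(s_+-s'_+)(s-s')$. By \eqref{eq:dirichlet}, this gives $\langle f,\Delta f\rangle\le\langle f,\Delta h\rangle=\langle f,h\rangle$. Lemma~\ref{lem:spectrum} then yields
\[
F_1+\Bigl(2-\frac2N\Bigr)F_2\le\langle f,\Delta f\rangle\le\langle f,h\rangle=\mu^2+F_1+F_2+t\mu.
\]
This proves \eqref{eq:F2}, and it also shows that $\langle f,h\rangle\ge0$.

\item[Inequality \eqref{eq:F1kneser}:] Since $f\ge0$, Lemma~\ref{lem:spectrum} gives
\[
0\le\langle f,\Kn f\rangle\le\mu^2-\frac k{N-k}\,F_1+\frac{k(k-1)}{(N-k)(N-k-1)}\,F_2.
\]
It remains to multiply by $(N-k)/k$.

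\item[Inequality \eqref{eq:F1slope}:] Write the projection of $f$ on $V_1$ as $f_1(T)=y(T)$. The function $\ind\{i\in T\}-\ind\{i+1\in T\}$ lies in $V_1$, so it has the same inner product with $f$ as with $f_1$. Dividing both inner products by $\PP[i\in T,\ i+1\notin T]$, we find
\[
y_i-y_{i+1}=\EE\bigl[(z(U)+z_i)_+-(z(U)+z_{i+1})_+\bigr],
\]
where $U$ is a uniform $(k-1)$-subset of $[N]\setminus\{i,i+1\}$. The integrand lies between $0$ and $(z_i-z_{i+1})\ind\{z(U)+z_i\ge0\}$. Hence $0\le y_i-y_{i+1}\le\pi(z_i-z_{i+1})$, and summing over consecutive indices gives
\[
0\le y_i-y_j\le\pi\,(z_i-z_j),\qquad i<j.
\]
For any $\vy,\vy'\in\RR^N$, the covariance of two sample sums is
\[
\Cov[y(T),y'(T)]=\frac{k(N-k)}{N^2(N-1)}\sum_{i<j}(y_i-y_j)(y'_i-y'_j).
\]
Comparing the choices $\vy'=\vy$ and $\vy'=\vz$, we conclude that
\[
F_1=\langle f_1,f_1\rangle\le\pi\langle f_1,h\rangle=\pi\langle f,h\rangle\le\vartheta\bigl(\|f\|^2+t\mu\bigr).\qedhere
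\]
\end{description}
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Lemma~\ref{lem:excess}]
For any population $\vz$ and any event $E$, we have
\begin{equation}\label{eq:firstmoment}
\mu+t=\EE[z(T)_-]\ge\EE[-z(T)\ind_E].
\end{equation}

\begin{description}
\item[\ref{it:one}] Let $U$ and $W$ consist of the first $k-1$ and the first $k$ elements in a uniformly random ordering of $\{2,\ldots,n\}$. The $m$ entries of this population outside $U$ have sum $-x_1-x(U)$, so
\[
\EE[x(W)\mid U]=-x_1+\Bigl(1-\frac1m\Bigr)\{x_1+x(U)\}.
\]
This is at most $-x_1$ on the event $E=\{x_1+x(U)<0\}$, which has probability $u$. By \eqref{eq:firstmoment},
\[
\mu_1+t_1\ge u\,x_1=\frac{n-1}k\,u\,t_1\ge4u\,t_1.
\]

\item[\ref{it:two}] Now let $R\subset U\subset W$ consist of the first $k-2$, $k-1$ and $k$ elements in a uniformly random ordering of $\{3,\ldots,n\}$. Put $s=x_1+x_2$ and $\eta=1/(m-1)$. The events
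\[
E_{12}=\{x(R)<-s\},\qquad E_1=\{x(U)<-x_1\},\qquad E_2=\{x(U)<-x_2\}
\]
have probabilities $1-a_{12}$, $1-a_1$ and $1-a_2$. They satisfy $E_{12}\subseteq E_1\subseteq E_2$, because $x(U)\le x(R)+x_2$ and $x_1\ge x_2$. In particular, $a_{12}\ge a_1\ge a_2$. As $u$ is a convex combination of $1-a_1$ and $1-a_{12}$, it follows that
\begin{equation}\label{eq:order}
1-a_2\ge1-a_1\ge u>0.
\end{equation}

The population $(x_3,\ldots,x_n)$ has sum $-s$. It has $m$ entries outside $R$ and $m-1$ entries outside $U$. Hence
\[
\EE[x(W)\mid R]=\Bigl(1-\frac2m\Bigr)x(R)-\frac{2s}m,\qquad
\EE[x(W)\mid R,U]=(1-\eta)\,x(U)-\eta s.
\]
The first expression is at most $-s$ on $E_{12}$. The second is at most $-(x_1+\eta x_2)$ on $E_1$, and at most $-(x_2+\eta x_1)$ on $E_2$. We apply \eqref{eq:firstmoment} with $E=E_2$, split into $E_{12}$, $E_1\setminus E_{12}$ and $E_2\setminus E_1$. This gives
\begin{align*}
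\mu_2+t_2&\ge(1-a_{12})\,s+(a_{12}-a_1)(x_1+\eta x_2)+(a_1-a_2)(x_2+\eta x_1)\\
&=(x_1-x_2)\,C_0+2x_2\,C_1,
\end{align*}
where
\[
C_0=1-a_1+\eta(a_1-a_2),\qquad C_1=\frac{1+\eta}2\Bigl\{1-a_2+\frac{m-2}m\,(1-a_{12})\Bigr\}.
\]
The coefficients $x_1-x_2$ and $2x_2$ are nonnegative, and their sum is $s=(n-2)t_2/k$. Therefore
\[
\frac{\mu_2}{t_2}\ge\frac{n-2}k\,\min(C_0,C_1)-1.
\]

By \eqref{eq:order} and $(n-2)/k\ge4-1/k\ge3.875$, we have
\[
\frac{n-2}k\,C_0-1\ge3.875\,u-1>L_0.
\]
Next, $(n-2)(1+\eta)/k>4$. This is clear for $n\ge4k+2$, and for $n=4k+1$ the left-hand side equals $4+(k-1)/(3k^2)$. Since $m\ge25$, we also have $(m-2)/m\ge0.92$. Using $1-a_2>0$, we obtain
\[
\frac{n-2}k\,C_1-1>2\bigl\{1-a_2+0.92\,(1-a_{12})\bigr\}-1=L_1.\qedhere
\]
\end{description}
\end{proof}

\renewcommand\refname{REFERENCES}
\end{document}
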